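\documentclass{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\D}{\mathscr{D}}

\title{Multiphase Asymptotics for the Benjamin-Ono Hierarchy and Its Conserved Densities in the Zero-Dispersion Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We resolve the oscillations that the Benjamin-Ono hierarchy generates from an arbitrary real $H^\infty$ initial condition when the dispersion is small. Away from the caustic of the inviscid Burgers hierarchy, the solution and all of its conserved densities have complete asymptotic expansions. The leading terms are modulated multiphase waves with explicit phases, and they are also accurate in $L^2$ on the whole line. It follows that every density converges weakly in $L^2$ at fixed times, as Miller and Xu expected.
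\end{abstract}

\section{Introduction}
Long internal waves of small amplitude, moving in one direction along the interface between a thin layer of light fluid and a deep layer of heavier fluid, are modeled by the Benjamin-Ono equation
\begin{equation}\label{BO}
u_t+2uu_x+\epsilon\mathcal{H}[u_{xx}]=0,\qquad \mathcal{H}[f](x):=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{f(y)\,dy}{y-x}.
\end{equation}
When $\epsilon>0$ is small, a smooth wave first steepens and then breaks up into oscillations of wavelength $O(\epsilon)$. One may ask for the local averages of these oscillations (weak limits) or for the oscillations themselves (strong asymptotics).

Weak limits came first. Miller and Xu treated \eqref{BO} in \cite{MX11}, and the whole hierarchy with its conserved densities $D_1=u,D_2,\dots$ in \cite{MX12}. They took positive data with one maximum and replaced them by reflectionless approximations. They showed that $mD_m$ tends to the alternating sum of the $m$th powers of the branches of the multivalued Burgers solution. For $m\ge2$ this was convergence of distributions in the time $t_{m-1}$, and they expected it to hold in $L^2(\R_x)$ at fixed times, as it does for $u$. G\'erard's explicit solution formula \cite{G23} later gave the weak limit of the true solution of \eqref{BO} for general data \cite{G24}. G\'erard and He \cite{GH} recently found the weak limit of $u$ for each single flow of the hierarchy.

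Strong asymptotics were obtained by Blackstone, Gassot, G\'erard and Miller \cite{BGGM}, for equation \eqref{BO} and rational data. They proved that $u$ is within $O(\epsilon)$ of a modulated Dobrokhotov-Krichever wave \cite{DK} away from a discriminant locus, and close to it in $L^2$ when there is at most one phase. See \cite{GGM} for a survey.

Our aim is to obtain strong asymptotics for all flows at once, for all of the densities, and to all orders in $\epsilon$ (Theorem~\ref{main}). We work with the true solution, for any real $H^\infty$ initial condition and any number of phases. The weak limits expected in \cite{MX12} follow, and we also prove them for the reflectionless solutions used there (Theorem~\ref{ensemble}).

The analysis in \cite{BGGM} reduces the explicit formula to a first-order differential equation. For the higher flows that formula contains powers of a nonlocal operator, and we proceed differently. We build an approximate solution from oscillatory integrals and a low-frequency correction. The correction is governed by a scalar Riemann-Hilbert problem on the curve where a certain polynomial is real, and this problem yields the phases.

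\section{The Benjamin-Ono Hierarchy}
Let $\mathscr{P}$ be the space of real functions in $H^\infty(\R)=\bigcap_sH^s(\R)$. Let $\Pi$ be the projection onto positive frequencies and $\Pi_-:=1-\Pi$. Their ranges in $H^s$ are $H^s_\pm$, whose elements extend holomorphically to the half-planes $\C_\pm$. We write $u_+:=\Pi u$, $u_-:=\Pi_-u$ and $T_af:=\Pi(af)$. Unmarked norms are in $L^2$. For a function of the spectral parameter we put $F^\#(\lambda):=\overline{F(\bar\lambda)}$. Throughout, $0<\epsilon\le1$.

\subsection{Conserved Densities}
For $u\in\mathscr{P}$, the Lax operator $L:=T_u+i\epsilon\partial_x$ is self-adjoint with domain $H^1_+$. (Our sign is opposite to the usual one.) Put $N_0:=1$ and $N_j:=L^{j-1}u_+$. The Kaup-Matsuno integrals \cite{KM} are $I_{m+1}=\langle L^{m-1}u_+,u_+\rangle$, and the densities of \cite{MX12} are
\begin{equation}\label{Dm}
D_m:=\frac1m\frac{\delta I_{m+1}}{\delta u}=\frac1m\sum_{j=0}^mN_j\overline{N_{m-j}},\qquad m\ge1 .
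\end{equation}
Thus $D_1=u$ and $2D_2=u^2+\epsilon\mathcal{H}[u_x]$. The hierarchy is
\begin{equation}\label{hier}
u_{t_k}+(k+1)\partial_xD_{k+1}=0,\qquad k=1,\dots,K.
\end{equation}
We write $\bt=(t_1,\dots,t_K)$ and
\[
\psi(\lambda):=\sum_{k=1}^K(k+1)t_k\lambda^k .
\]
With $R:=(\lambda-L)^{-1}$, the function $N(\lambda):=1+Ru_+$ generates the $N_j$, and $NN^\#\sim1+\sum_m mD_m\lambda^{-m}$. It satisfies
\begin{equation}\label{Neq}
(\lambda-u)N-i\epsilon N_x=\check N,\qquad \check N:=\lambda-\Pi_-(uN)\in\lambda+H^\infty_- .
\end{equation}

\subsection{The Lax Pair}
The identities here and in the next subsection go back to \cite{Sun,G23,KLV,GH}. We derive them in the form that we need.

Let $\X$ be the space of $f\in H^\infty_+$ for which $Gf:=xf+Jf$ lies in $H^\infty_+$ for some constant $Jf$. Then $Jf=\hat f(0+)/(2\pi i)=-\lim_{x\to\infty}xf(x)$. For $z\in\overline{\C_+}$ the map $G-z:\X\to H^\infty_+$ is bijective, and
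\begin{equation}\label{eval}
(G-z)^{-1}g=\frac{g-g(z)}{x-z},\qquad J(G-z)^{-1}g=g(z).
\end{equation}
For $a\in H^\infty$ we have $[G,T_a]=-(\Pi a)J$ and $2\pi iJT_af=\int af\,dx$. Hence
\begin{equation}\label{comm}
[G,L]=-i\epsilon-u_+J,\qquad 2\pi iJLf=\langle f,u_+\rangle .
\end{equation}

The group $e^{i\sigma L}$ is a bounded perturbation of translation in each norm $\|f\|_{H^s}+\|Gf\|_{H^s}$. By \eqref{comm} and Duhamel's formula it grows like $O(1+\sigma^2)$ in these norms. If the derivatives of $\varphi$ are polynomially bounded, write $\varphi=(\lambda+i)^n\varphi_n$ with $\varphi_n\in H^4$. Fourier inversion then shows that $\varphi(L)$ preserves $\X$.

Put $S:=T_NT_{N^\#}$ and $B(\lambda):=i\epsilon^{-1}(\lambda R-S)$. By \eqref{Neq},
\[
(\lambda-L)S=T_{\check NN^\#}-i\epsilon T_N\partial_xT_{N^\#}.
\]
Subtracting this from the adjoint of the same identity at $\bar\lambda$ gives $[L,S]=i\epsilon T_{(NN^\#)_x}$. Moreover,
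\begin{equation}\label{GR}
JS=JT_{N^\#}=\lambda JR,\qquad [G,S]=-(N-1)\lambda JR,\qquad [G,R]=-i\epsilon R^2-(N-1)JR .
\end{equation}
So $[B,L]=-T_{(NN^\#)_x}$, $JB=0$ and $[G,B]=\lambda R^2$. The coefficient of $\lambda^{-m}$ in $B$ is $B_m=i\epsilon^{-1}(L^m-S_m)$, where $S_m=\sum_jT_{N_j}T_{\overline{N_{m-j}}}$. It satisfies
\begin{equation}\label{Lax}
[B_m,L]=-T_{m\partial_xD_m},\qquad JB_m=0,\qquad [G,B_m]=mL^{m-1}.
\end{equation}

\subsection{Solution of the Hierarchy}
\begin{proposition}\label{flow}
For $u_0\in\mathscr{P}$, equations \eqref{hier} have a unique solution $u\in C^\infty(\R^K;\mathscr{P})$ with $u|_{\bt=0}=u_0$. Let $L_0$ be the Lax operator of $u_0$. There is a unitary operator $U=U(\bt)$ on $H^0_+$, mapping each of $H^\infty_+$ and $\X$ onto itself, such that
\begin{equation}\label{U}
LU=UL_0,\qquad Uu_{0+}=u_+,\qquad JU=J,\qquad GU=U(G+\psi(L_0)).
\end{equation}
For integers $s\ge1$ we have $\|Ug\|_{H^s}\le C_s\epsilon^{-c_s}\|g\|_{H^s}$, with $c_1=2$ and constants independent of $\bt$.
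\end{proposition}
\begin{proof}
First consider a solution of the single flow with $m=k+1$. Let $V$ solve $V_t=-i\epsilon^{-1}S_mV$, $V(0)=1$. The generator is skew-adjoint, and it is bounded in the norms of $H^s_+$ and $\X$. By \eqref{Lax}, $LV=VL_0$, so $U:=Ve^{itL_0^m/\epsilon}$ satisfies $U_t=B_mU$. The rest of \eqref{Lax} gives $JU=J$ and $GU=U(G+mtL_0^{m-1})$. Therefore $[G,L]U=U[G,L_0]$, which by \eqref{comm} means that $Uu_{0+}=u_+$.

In particular $\|u\|$ is conserved. Since $\|T_uf\|\le\|u\|\|f\|^{1/2}\|f'\|^{1/2}$, we get
\begin{equation}\label{H1}
\|f\|_{H^1}\le C\epsilon^{-2}(\|Lf\|+\|f\|).
\end{equation}
The higher bounds follow by induction from $\epsilon\|f\|_{H^{s+1}}\le C\|Lf\|_{H^s}+C(1+\|u\|_{H^s})\|f\|_{H^s}$, with $f=Ug$.

For existence we use commuting flows, as in \cite{KLV}. Choose real $c_j$ with $\sum_{j=1}^mc_jj^{-a}=\delta_{am}$ for $1\le a\le m$. For large $\kappa$ consider
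\[
u_t=-\kappa^m\partial_x\sum_{j=1}^mc_j|N(j\kappa)|^2 .
\]
Since $R$ gains a derivative, this is an ordinary differential equation in each $H^s$, $s\ge1$, with a tame vector field. The argument above applies with the bounded generator $\kappa^m\sum c_jB(j\kappa)$. So the spectrum of $L$ is conserved, and the solution is global and bounded in every $H^s$ independently of $\kappa$. As $\kappa\to\infty$ the vector field tends to $-m\partial_xD_m$, uniformly on bounded subsets of $\mathscr{P}$. Products and $\Pi$ are weakly continuous on such subsets, so a weak limit solves the $k$th flow.

Composing the flows in any order gives \eqref{U}. Then \eqref{eval} gives $u_+(z)=J(G+\psi(L_0)-z)^{-1}u_{0+}$. This proves uniqueness and shows that the flows commute.
\end{proof}

\section{Setting up the Zero-Dispersion Limit}
\subsection{Formulation of the Problem}
Fix $u_0\in\mathscr{P}$, independent of $\epsilon$, and put $M:=\|u_0\|_\infty$. We now regard $x$ as a parameter and let operators act in a variable $y$. Define
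\[
\A_\epsilon:=G+\psi(L_0)-x .
\]
For $f\in\X$, \eqref{eval} and \eqref{U} give $(U\A_\epsilon f)(x)=Jf$. Since $N_j=UL_0^{j-1}u_{0+}$, it follows that
\begin{equation}\label{stab}
|N_j(x,\bt)-Jf|\le C\epsilon^{-2}\|\A_\epsilon f-L_0^{j-1}u_{0+}\|_{H^1}.
\end{equation}
It therefore suffices to solve $\A_\epsilon f=L_0^{j-1}u_{0+}$ up to an arbitrarily high power of $\epsilon$.

\subsection{The Inviscid Burgers Hierarchy}
Put
\[
Y(\lambda):=x-\psi(\lambda),\qquad b(\lambda):=\lambda-u_0(Y(\lambda)).
\]
The real zeros of $b$ are the branches of the multivalued solution of $v_{t_k}+(v^{k+1})_x=0$ with initial condition $u_0$. The \emph{caustic} $\mathcal{C}$ is the closed set of $(x,\bt)$ for which $b$ has a multiple real zero. For fixed $\bt$ it consists of the critical values of $y\mapsto y+\psi(u_0(y))$, a compact null set by Sard's theorem.

Off $\mathcal{C}$ there are $2P+1$ zeros $v_0<\dots<v_{2P}$. They are smooth in $(x,\bt)$, and $P$ is locally constant. We put
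\[
y_l:=Y(v_l),\qquad p_l:=b'(v_l)=1+\psi'(v_l)u_0'(y_l).
\]
The $y_l$ are distinct because $u_0(y_l)=v_l$. Also $(-1)^lp_l>0$. In particular, for odd $l$ the sign $\varsigma_l:=\operatorname{sgn}\psi'(v_l)$ is nonzero.

\subsection{Modulated Multiphase Waves}
Define $\bar v:=\sum_l(-1)^lv_l$, a rational function $Q$, and numbers $r_l>0$ by
\begin{equation}\label{Q}
Q(\lambda):=\frac{\prod_{j=0}^P(\lambda-v_{2j})}{\prod_{j=1}^P(\lambda-v_{2j-1})}=\lambda-\bar v-\sum_{j=1}^P\frac{r_{2j-1}^2}{\lambda-v_{2j-1}},\qquad r_{2j}^2:=Q'(v_{2j}).
\end{equation}
For $\theta\in\mathbb{T}^P$ let $\zeta_j:=e^{i\theta_j}$ and $\mathbf{Z}:=\operatorname{diag}(\zeta_j)$. Define
\[
\mathbf{C}_{jk}:=\frac{r_{2j-1}}{r_{2k}(v_{2j-1}-v_{2k})}\quad(1\le j,k\le P),\qquad \tau:=\det(1-\mathbf{CZ}),\qquad W_j:=1-2\operatorname{Re}\big(\zeta_j\partial_{\zeta_j}\log\tau\big).
\]
Up to normalization, $\tau$ is the determinant of \cite{DK}. The profile of the $m$th density will be
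\begin{equation}\label{profile}
\D_m(x,\bt,\theta):=\frac1m\Big(v_0^m+\sum_{j=1}^PW_j(\theta)\,(v_{2j}^m-v_{2j-1}^m)\Big).
\end{equation}
For example, if $P=1$ then $W_1=(1-r^2)/(1+r^2+2r\cos\theta_1)$ with $r^2=(v_1-v_0)/(v_2-v_0)$.

To define the phases, suppose that $\psi\not\equiv0$, as is the case if $P\ge1$. Let
\[
\Sigma:=\{\lambda\in\C:\psi(\lambda)\in\R\},\qquad \Omega_\pm:=\{\lambda:\pm\operatorname{Im}Y(\lambda)>0\}.
\]
We orient $\Sigma$ so that $Y$ increases, which puts $\Omega_+$ on the left. The function $b$ is defined on all of $\Sigma$. The ratio $Q/b$ is positive on the real line. Elsewhere on $\Sigma$ it avoids $(-\infty,0]$, because $\operatorname{Im}Q$ and $\operatorname{Im}b$ both have the sign of $\operatorname{Im}\lambda$. With the principal logarithm, put
\begin{equation}\label{phases}
\Theta_j:=\int_{v_{2j-1}}^{v_{2j}}b\,\psi'\,d\lambda,\qquad
\Phi_l:=\frac1{2\pi}\,\mathrm{p.v.}\!\int_\Sigma\log\frac{Q(\lambda)}{b(\lambda)}\,\frac{d\lambda}{\lambda-v_l},\qquad
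\theta^\epsilon_j:=\frac{\Theta_j}\epsilon+\Phi_{2j}-\Phi_{2j-1}.
\end{equation}
The $\Phi_l$ are real by conjugation symmetry, and $\partial_x\Theta_j=v_{2j}-v_{2j-1}>0$. For $K=1$ the contour is the real line, and $\pi-\theta_j^\epsilon$ is the phase found in \cite{BGGM}.

\begin{proposition}\label{algebra}
The polynomial $\tau$ has no zeros in the closed polydisc $|\zeta_j|\le1$. For $\theta\in\mathbb{T}^P$, put $\sigma:=(1/r_{2k})_{k=1}^P$, $\eta:=\sigma^{\mathsf T}\mathbf{Z}(1-\mathbf{CZ})^{-1}$ and
\[
\mathcal{N}(\mu):=1-\sum_{j=1}^P\frac{\eta_jr_{2j-1}}{\mu-v_{2j-1}}.
\]
Then $W_j=|\eta_j|^2$, and $\mu\mathcal{N}\mathcal{N}^\#/Q=1+\sum_{m\ge1}m\D_m\mu^{-m}$ for large $\mu$.
\end{proposition}
\begin{proof}
Divided differences of \eqref{Q} at the points $v_{2k}$ give $\mathbf{C}^{\mathsf T}\mathbf{C}=1-\sigma\sigma^{\mathsf T}$. Suppose that $\mathbf{a}=\mathbf{Ca}'$ with $\mathbf{a}'=\mathbf{Za}$ and $|\zeta_j|\le1$. Taking norms shows that $\sigma^{\mathsf T}\mathbf{a}'=0$ and $|\mathbf{a}'_j|=|\mathbf{a}_j|$. Since $(v_{2j-1}-v_{2k})\mathbf{C}_{jk}=r_{2j-1}\sigma_k$, we then have $\operatorname{diag}(v_{2j-1})\mathbf{a}=\mathbf{C}\operatorname{diag}(v_{2k})\mathbf{a}'$. Pairing with $\mathbf{a}$ gives $\sum v_{2j-1}|\mathbf{a}_j|^2=\sum v_{2j}|\mathbf{a}_j|^2$. Hence $\mathbf{a}=0$, and $\tau\ne0$.

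On the torus, $1-(\mathbf{CZ})^*\mathbf{CZ}=\mathbf{Z}^*\sigma\sigma^{\mathsf T}\mathbf{Z}$. Therefore
\[
\eta^*\eta=(1-\mathbf{CZ})^{-1}+\big((1-\mathbf{CZ})^{-1}\big)^*-1,
\]
and the diagonal of this identity reads $|\eta_j|^2=W_j$. The definition of $\eta$ gives $\mathcal{N}(v_{2k})/r_{2k}=(\sigma^{\mathsf T}+\eta\mathbf{C})_k=\eta_k/\zeta_k$. So $\mathcal{N}\mathcal{N}^\#/Q$ has simple poles, with residue $W_j$ at $v_{2j}$ and $-W_j$ at $v_{2j-1}$ for $j\ge1$. It behaves like $1/\mu$ at infinity, so its residue at $v_0$ is $1$. Expanding the partial fractions completes the proof.
\end{proof}

\section{The Low-Frequency Problem}
In this section $(x,\bt)\notin\mathcal{C}$, we write $u$ for $u_0$ and $T$ for $T_{u_0}$, and we study $\A_0=G+\psi(T)-x$. Let
\[
e_l:=(y-y_l+i0)^{-1}=-2\pi i\,\Pi\delta_{y_l},\qquad \E:=\X\oplus\operatorname{span}\{e_0,\dots,e_{2P}\}.
\]
The coefficient of $e_l$ in $f\in\E$ is denoted by $\alpha_l$. We have
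\[
Je_l=-1,\qquad Ge_l=y_le_l,\qquad Te_l=v_le_l+(G-y_l)^{-1}u_+ .
\]
So $T$ preserves $\E$. Since $y_l+\psi(v_l)=x$, the operator $\A_0$ maps $\E$ into $H^\infty_+$.

\subsection{A Scalar Riemann-Hilbert Problem}
The following reduction is modeled on the classical passage from commutative matrix Wiener-Hopf problems to scalar problems on a Riemann surface \cite{Moiseev}.

Let $\psi$ have degree $d\ge1$, and suppose that $\A_0f=g$ with $f\in\E$. The function
\[
f_\lambda:=\frac{\psi(T)-\psi(\lambda)}{T-\lambda}f
\]
is a polynomial of degree at most $d-1$ in $\lambda$, with coefficients in $\E$. It satisfies $(T-\lambda)f_\lambda=g-Jf-(y-Y(\lambda))f$. Define
\[
F_+(\lambda):=-f_\lambda(Y(\lambda))\ \text{ in }\Omega_+,\qquad
F_-(\lambda):=\big(\Pi_-(uf_\lambda)\big)(Y(\lambda))-Jf\ \text{ in }\Omega_- .
\]
Setting $y=Y(\lambda)$ in the equation for $f_\lambda$ gives
\begin{equation}\label{jump}
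bF_+=F_-+g\circ Y\quad\text{on }\Sigma .
\end{equation}
The coefficient of $e_l$ in $f_\lambda$ is $\alpha_l(\psi(v_l)-\psi(\lambda))/(v_l-\lambda)$, and $Y(\lambda)-y_l=\psi(v_l)-\psi(\lambda)$. Hence $F_+-\sum_l\alpha_l/(\lambda-v_l)$ is continuous on $\overline{\Omega_+}$. The coefficients of $\Pi_-(uf_\lambda)$ are complex conjugates of elements of $\X$, so $F_-$ is continuous on $\overline{\Omega_-}$. From $yf(y)\to-Jf$ we get
\begin{equation}\label{infty}
F_+=-Jf/\lambda+o(1/\lambda),\qquad F_-=-Jf+o(1),\qquad\lambda\to\infty .
\end{equation}

Now let $F$ and $F'$ be two pairs with this local behavior and polynomial growth, both satisfying the homogeneous relation $F_-=bF_+$. Define
\[
\{F,F'\}:=F_+(F'_-)^\#\ \text{ in }\Omega_+,\qquad \{F,F'\}:=F_-(F'_+)^\#\ \text{ in }\Omega_- .
\]
The two expressions agree on $\Sigma$ because $b^\#=b$. By Morera's theorem $\{F,F'\}$ is rational. Since $F'_-(v_l)=p_l\alpha_l'$, it has at most a simple pole at $v_l$, with residue $p_l\alpha_l\overline{\alpha'_l}$.

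\subsection{Solvability}
\begin{proposition}\label{solve}
For any $g\in H^\infty_+$ and any prescribed $\alpha_0,\alpha_2,\dots,\alpha_{2P}$, the equation $\A_0f=g$ has exactly one solution $f\in\E$. Its coefficients $\alpha_l$ and its component in $\X$ depend continuously on the data, and smoothly on $(x,\bt)$ and on any parameters that enter the data smoothly.
\end{proposition}
\begin{proof}
Subtracting multiples of the $e_{2j}$, we may take the even coefficients to be zero.

\emph{Uniqueness.} For $\psi\equiv0$ this is \eqref{eval}. Otherwise let $g=0$. Then $\{F,F\}=\sum_lp_l|\alpha_l|^2/(\lambda-v_l)$, and \eqref{infty} gives $\sum_lp_l|\alpha_l|^2=|Jf|^2$. Only odd $l$ contribute, and for these $p_l<0$. So all $\alpha_l$ vanish and $\{F,F\}\equiv0$. Thus $F$ vanishes on some component of $\C\setminus\Sigma$. The relation $F_-=bF_+$ spreads this to every component. For generic $y\in\C_+$, the polynomial $\lambda\mapsto f_\lambda(y)$ then has $d$ distinct roots. Its top coefficient is a nonzero multiple of $f(y)$, so $f=0$.

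\emph{Existence.} Write $\A_0=\A^\flat+\mathcal{K}$ with $\A^\flat:=G+T_{\psi(u)}-x$. Each term of $\mathcal{K}=\psi(T)-T_{\psi(u)}$ contains the Hankel operator $\Pi u\Pi_-$. Its Fourier kernel is a multiple of $\hat u(k-k')$ on $k>0>k'$, so it is Hilbert-Schmidt from $H^{-s}$ to $H^s$ for every $s$.

The symbol $p(y):=y-x+\psi(u(y))$ of $\A^\flat$ has the simple zeros $y_l$ and no others. Hence $p=q\,(1+y^2)^{-P}\prod_l(y-y_l)$ with $q>0$ and $q-1\in H^\infty$. Put $q_+:=e^{\Pi\log q}$ and $q_-:=q/q_+$, and factor $p=\pi_+\pi_-$ with
\[
\pi_+:=q_+\prod_{l\text{ odd}}\frac{y-y_l}{y+i},\qquad \frac1{\pi_-}=\frac1{q_-}\sum_{l\text{ even}}\frac{\gamma_l}{y-y_l}.
\]
The constants $\gamma_l$ come from partial fractions. Taking boundary values from $\C_+$, define
\[
Eg:=\frac1{\pi_+}\sum_{l\text{ even}}\gamma_l(G-y_l)^{-1}\Pi(g/q_-).
\]
This lies in $\E$ and has no even coefficients. Furthermore,
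\[
pEg-g=-\sum_{l\text{ even}}\frac{\gamma_l\pi_-}{y-y_l}\Big(\Pi_-(g/q_-)+\big(\Pi(g/q_-)\big)(y_l)\Big)\in\C+H^\infty_- .
\]
So $\A^\flat Eg-g$ belongs to both $H^\infty_+$ and $\C+H^\infty_-$, and hence vanishes.

For $s\ge2$, $E$ is bounded from $H^s_+$ to $H^{-1}_+$, so $\mathcal{K}E$ is compact on $H^s_+$ with range in $H^\infty_+$. By uniqueness $1+\mathcal{K}E$ is injective, and so it is invertible. The solution is $f=E(1+\mathcal{K}E)^{-1}g$. Each derivative of $E$ in $(x,\bt)$ costs finitely many derivatives in $y$. Thus $\mathcal{K}E$ is as smooth as we wish in the operator norm of $H^s_+$ when $s$ is large. This gives the smooth dependence, also where the degree of $\psi$ drops.
\end{proof}

\subsection{The Phase Shifts}
Let $\psi\not\equiv0$, and let $f$ be the solution with $g=u_+$ and no even coefficients. On $\Sigma$ we have $u_+\circ Y=\lambda-b-u_-\circ Y$. So by \eqref{jump} the pair
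\[
\Xi_+:=1+F_+,\qquad \Xi_-:=\lambda-u_-\circ Y+F_-
\]
satisfies $\Xi_-=b\,\Xi_+$. The rational function $\{\Xi,\Xi\}$ is asymptotic to $\lambda$, has at most simple poles at the odd $v_l$, and vanishes at the even ones. Therefore
\begin{equation}\label{XiQ}
\{\Xi,\Xi\}=Q,\qquad\text{and}\qquad \Xi_+\Xi_+^\#=Q/b\ \text{ on }\Sigma .
\end{equation}
Let $\rho_l$ be the value of $\Xi_+$ at $v_l$ for even $l$, and its residue there for odd $l$. By Proposition~\ref{solve} these numbers are smooth in $(x,\bt)$.

\begin{proposition}\label{shift}
We have $\rho_l=r_l|p_l|^{-1/2}e^{-i\Phi_l}$ for even $l$, and $\rho_l=-i\varsigma_lr_l|p_l|^{-1/2}e^{-i\Phi_l}$ for odd $l$. In particular $e^{i\Phi_l}$ is smooth.
\end{proposition}
\begin{proof}
The moduli follow from \eqref{XiQ}, which also shows that $\Xi_+$ has no zeros in $\overline{\Omega_+}$. Let $\ell:=\log(Q/b)$ and
\[
\Gamma(\lambda):=\frac1{2\pi i}\int_\Sigma\frac{\ell(\mu)\,d\mu}{\mu-\lambda}.
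\]
Away from the odd $v_l$, $\ell$ is locally Lipschitz on $\Sigma$, including at self-intersections. At infinity it is $O(1/\lambda)$, with a polynomially bounded derivative. Since $\Sigma$ is the oriented boundary of $\Omega_+$, the function $\Gamma$ is continuous up to $\Sigma$ away from the odd $v_l$, and it tends to zero at infinity. Near an odd $v_l$ the contour is just the real line, and $\ell+2\log|\lambda-v_l|$ is smooth. There $\Gamma=\mp\log(\lambda-v_l)+O(1)$ in $\Omega_\pm$.

By \eqref{XiQ}, the function equal to $\Xi_+e^{-\Gamma}$ in $\Omega_+$ and to $e^{-\Gamma}/\Xi_+^\#$ in $\Omega_-$ has no jump. It is bounded and tends to $1$, so $\Xi_+=e^\Gamma$.

For even $l$, Plemelj's formula gives $\Gamma_+(v_l)=\frac12\ell(v_l)-i\Phi_l$. This holds at a self-intersection too, since $\Omega_+$ fills half of the angle there. For odd $l$, approach within $\Omega_+$ along $\lambda=v_l-i\varsigma_ls$, $s\downarrow0$. The term $-2\log|\mu-v_l|$, integrated over a symmetric interval, contributes a real number to $\Gamma$ and nothing to $\Phi_l$. So $\operatorname{Im}\Gamma\to-\Phi_l$, while $\Xi_+\sim\rho_l/(-i\varsigma_ls)$.
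\end{proof}

\subsection{Coupling the Singularities in Pairs}
For $f\in\E$ put $a_l:=r_l\alpha_l/\rho_l$. For $\theta\in\mathbb{T}^P$ define
\[
\E_\theta:=\{f\in\E:\ \alpha_0=0,\ \ a_{2j}=\zeta_ja_{2j-1}\text{ for }1\le j\le P\}.
\]
When $P=0$ this is $\X$.

\begin{proposition}\label{closed}
The map $\A_0:\E_\theta\to H^\infty_+$ is bijective, and its inverse depends smoothly on $(x,\bt,\theta)$. The numbers $N_{0,0}:=1$ and $N_{j,0}:=J\A_0^{-1}T^{j-1}u_+$ satisfy
\[
\sum_{j=0}^mN_{j,0}\overline{N_{m-j,0}}=m\D_m .
\]
\end{proposition}
\begin{proof}
For $\psi\equiv0$, bijectivity is \eqref{eval} and the identity follows by continuity. So let $\psi\not\equiv0$.

Take $\mu\notin\Sigma$ large, and let $n(y;\mu):=1+(\mu-T)^{-1}u_+$. As in \eqref{Neq}, $\check n:=(\mu-u)n$ lies in $\mu+H^\infty_-$. The function $n\check n^\#=\check nn^\#$ extends boundedly to both half-planes in $y$, so it equals $\mu$.

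Suppose that $f\in\E_\theta$ and $\A_0f=n-1$. At $y=Y(\lambda)$ with $\lambda\in\Sigma$ we have $n=(\check n-bn)/(\mu-\lambda)$. So the pair
\[
F'_+:=F_++\frac{n\circ Y}{\mu-\lambda},\qquad F'_-:=F_--1+\frac{\check n\circ Y}{\mu-\lambda}
\]
satisfies $F'_-=bF'_+$, with one extra pole at $\mu$. The rational function $\mathcal{R}:=\{F',\Xi\}/Q$ equals $F'_\pm/\Xi_\pm$ in $\Omega_\pm$. By \eqref{infty} it is $-(1+Jf)/\lambda+o(1/\lambda)$ at infinity. Reading off its poles, we find
\begin{equation}\label{R}
\mathcal{R}(\lambda)=\frac{c(\mu)}{\mu-\lambda}+\sum_{k=1}^P\frac{a_{2k}}{r_{2k}(\lambda-v_{2k})},\qquad a_{2j-1}=r_{2j-1}\mathcal{R}(v_{2j-1}).
\end{equation}
Here $c(\mu)=n(Y(\mu);\mu)/\Xi_+(\mu)$ in $\Omega_+$, and $c(\mu)=\check n(Y(\mu);\mu)/\Xi_-(\mu)$ in $\Omega_-$. By \eqref{XiQ}, $cc^\#=\mu/Q$. For the vector $\mathbf{a}:=(a_{2j-1})_j$, equations \eqref{R} say that
\[
(1-\mathbf{CZ})\mathbf{a}=c(\mu)\Big(\frac{r_{2j-1}}{\mu-v_{2j-1}}\Big)_j,\qquad 1+Jf=c(\mu)-\sigma^{\mathsf T}\mathbf{Za}.
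\]

If instead $\A_0f=0$, the same computation with $F'=F$ gives $(1-\mathbf{CZ})\mathbf{a}=0$. Then $f=0$ by Propositions~\ref{algebra} and~\ref{solve}. By Proposition~\ref{solve}, solving in $\E_\theta$ amounts to $P$ linear equations for $\alpha_2,\dots,\alpha_{2P}$. We have just shown that they are nonsingular, which proves bijectivity and smoothness.

Returning to the right-hand side $n-1=\sum_{j\ge1}\mu^{-j}T^{j-1}u_+$, we obtain $\sum_jN_{j,0}\mu^{-j}=1+Jf=c(\mu)\mathcal{N}(\mu)$. The identity now follows from $cc^\#=\mu/Q$ and Proposition~\ref{algebra}.
\end{proof}

\section{Strong and Weak Limits of Conserved Densities}
We first add the high frequencies to the solution just found.

\begin{proposition}\label{expand}
There are smooth functions $N_{j,k}(x,\bt,\theta)$, with $N_{j,0}$ as above, such that for every $n$
\[
N_j(x,\bt)=\sum_{k<n}\epsilon^kN_{j,k}(x,\bt,\theta^\epsilon)+O(\epsilon^n),
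\]
uniformly on compact subsets of $\R^{K+1}\setminus\mathcal{C}$.
\end{proposition}
\begin{proof}
We work near a fixed point off $\mathcal{C}$. Let
\[
\phi(y,\lambda):=\int_0^yu_0(y')\,dy'-\lambda(y-x)-\sum_{k=1}^Kt_k\lambda^{k+1},\qquad \phi_l:=\phi(y_l,v_l).
\]
Then $\partial_y\phi=u_0(y)-\lambda$ and $\partial_\lambda\phi=Y(\lambda)-y$. Integrating along $y=Y(\lambda)$ gives $\phi_{2j}-\phi_{2j-1}=\Theta_j$.

For $1\le j\le P$ choose $\chi_j\in C_c^\infty(v_{2j-2},v_{2j+1})$ equal to $1$ near $[v_{2j-1},v_{2j}]$, where $v_{2P+1}:=\infty$. Note that $b>0$ on the support of $\chi_j'$. Define the Schwartz function
\[
w_j(y):=-\frac i\epsilon\,e^{-i(\phi_{2j-1}/\epsilon+\Phi_{2j-1})}\int_\R\chi_j(\lambda)e^{i\phi(y,\lambda)/\epsilon}\,d\lambda .
\]
Let $\mathcal{L}:=u_0+i\epsilon\partial_y$, with no projection. Applying $\mathcal{L}$ to $w_j$ multiplies the integrand by $\lambda$. Since $L_0\Pi=\Pi\mathcal{L}-\Pi u_0\Pi_-$ and $G\Pi=\Pi y$ on Schwartz functions,
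\begin{equation}\label{split}
\A_\epsilon\Pi w_j=\Pi\big(y-x+\psi(\mathcal{L})\big)w_j-\sum_{k=1}^K(k+1)t_k\sum_{a=0}^{k-1}L_0^{k-1-a}\,\Pi u_0\Pi_-\,\mathcal{L}^aw_j .
\end{equation}

Integration by parts shows that $(y-x+\psi(\mathcal{L}))w_j$ is $w_j$ with $\chi_j$ replaced by $-i\epsilon\chi_j'$. Its Fourier transform at a frequency $\xi/\epsilon\ge0$ is a double integral with phase $\phi-\xi y$. On the support of $\chi_j'$ we have
\[
\partial_y(\phi-\xi y)\le-b(\lambda)-\xi+\|u_0'\|_\infty|\partial_\lambda\phi| .
\]
So the gradient of the phase has length at least $c(1+|y|+\xi)$, while its higher derivatives are bounded. Repeated integration by parts shows that the first term in \eqref{split} is $O(\epsilon^n)$ in $H^s$ for all $n$ and $s$.

Next, pair $\mathcal{L}^aw_j$ with a function having bounded derivatives, and apply the method of stationary phase in $(y,\lambda)$ \cite[Section 7.7]{H}. Large $|y|$ is negligible because $\partial_\lambda\phi=Y-y$. The critical points are $(y_l,v_l)$ for $l=2j-1,2j$. The Hessian has determinant $-p_l$, and its signature is $0$ for even $l$ and $-2\varsigma_l$ for odd $l$.

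Consequently, up to $O(\epsilon^n)$ in some $H^{-s}$, $\mathcal{L}^aw_j$ is a polynomial in $\epsilon$ whose coefficients are distributions supported at $y_{2j-1}$ and $y_{2j}$. These are smooth in $(x,\bt)$, affine in $\zeta_j=e^{i\theta_j^\epsilon}$, and independent of $\chi_j$. By Proposition~\ref{shift}, the leading term of $\Pi w_j$ is
\[
w_j^0:=\frac{\rho_{2j-1}}{r_{2j-1}}e_{2j-1}+\zeta_j\frac{\rho_{2j}}{r_{2j}}e_{2j}.
\]
The operator $\Pi u_0\Pi_-$ maps each $H^{-s}$ into $H^\infty_+$. So \eqref{split} shows that $\A_\epsilon\Pi w_j$ has a complete expansion in $H^\infty_+$, with coefficients smooth in $(x,\bt,\theta)$. The identity \eqref{split} also holds for $\epsilon=0$ with $\delta_{y_l}$ in place of $w_j$, so the leading term is $\A_0w_j^0$. Pairing with the constant $1$ shows that $J\Pi w_j$ has such an expansion too, with leading term $Jw_j^0$.

Let $g$ be one of the functions $L_0^au_{0+}$. It is a polynomial in $\epsilon$ with coefficients in $H^\infty_+$, and so is $\A_\epsilon f^\circ$ for any $f^\circ\in\X$. Treating $\theta$ as an independent parameter, we seek
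\[
f=\sum_{k<n+2}\epsilon^k\Big(\sum_{j=1}^Pc_{j,k}\Pi w_j+f^\circ_k\Big),\qquad c_{j,k}\in\C,\quad f_k^\circ\in\X .
\]
At order $\epsilon^k$, the equation $\A_\epsilon f=g$ says that $\A_0(\sum_jc_{j,k}w_j^0+f_k^\circ)$ is an element of $H^\infty_+$ determined by the earlier orders. Since $\E_\theta=\X\oplus\operatorname{span}\{w_j^0\}$, Proposition~\ref{closed} solves these equations in turn, smoothly in $(x,\bt,\theta)$. Setting $\theta=\theta^\epsilon$, we obtain $f\in\X$ with $\|\A_\epsilon f-g\|_{H^1}=O(\epsilon^{n+2})$. Now apply \eqref{stab} and expand $Jf$.
\end{proof}

To cross the caustic we need bounds that hold everywhere.

\begin{proposition}\label{bounds}
For each $m$, the quantity $\|D_m\|_{L^\infty(\R_x)}+\|D_m\|_{L^2(\R_x)}$ is bounded independently of $\epsilon$ and of $\bt\in\R^K$. Also $\|D_m\|_{L^2(|x|>\varrho)}\to0$ as $\varrho\to\infty$ and $\epsilon\to0$, locally uniformly in $\bt$.
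\end{proposition}
\begin{proof}
\emph{A positive measure.} Fix $(x,\bt)$. For $z\in\C_+$ let $k_z:=i/(2\pi(y-\bar z))$. Then $\langle g,k_z\rangle=g(z)$ and $Gk_z=\bar zk_z$. By \eqref{GR},
\[
(G-\bar z)Rk_z=-i\epsilon R^2k_z-(N-1)JRk_z,\qquad 2\pi i\lambda JRk_z=\overline{N(z;\bar\lambda)} .
\]
Evaluating the first identity at $z$ by means of \eqref{eval} gives
\[
\lambda^{-1}N(z;\lambda)\overline{N(z;\bar\lambda)}=2\pi\epsilon\langle R^2k_z,k_z\rangle+4\pi\operatorname{Im}z\,\langle Rk_z,k_z\rangle .
\]
As $z\to x$, $k_z$ converges in $H^{-1}$, and the last term is $O((\operatorname{Im}z)^{1/2})$. Since $L$ is unitarily equivalent to $L_0\le M$, we obtain a positive measure $\nu$ on $(-\infty,M]$ with
\begin{equation}\label{nu}
\frac{N(x;\lambda)N^\#(x;\lambda)}\lambda=\int\frac{d\nu(\mu)}{(\lambda-\mu)^2}.
\end{equation}
Let $\kappa:=(M+6)\epsilon^{-2}$. By \eqref{H1}, $|N(x;\kappa)|\le C$. Hence $\nu([-2\kappa,M])\le C\kappa$.

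\emph{Approximate analyticity.} For $|\lambda|>M$, the operator $R_T:=(\lambda-T_{u_0})^{-1}$ is bounded on every $H^s_+$. Fix $n\ge\max(6,m)$ and put
\[
\hat N(\lambda):=1+U\sum_{j<n}R_T(i\epsilon\partial_yR_T)^ju_{0+},\qquad\text{so that}\qquad N-\hat N=U(\lambda-L_0)^{-1}(i\epsilon\partial_yR_T)^nu_{0+}.
\]
This function is holomorphic in $|\lambda|>M$, and its Laurent coefficients up to order $n$ are the $N_j$. For $|\lambda|\ge M+1$, at the point $x$, we have $|\hat N|\le C\epsilon^{-2}$ and $|N-\hat N|\le C\epsilon^{n-2}/|\operatorname{Im}\lambda|$.

Let $h$ be holomorphic near the disc $|\lambda|\le M+3$, and real on the real axis. Take a smooth $\varphi$, bounded in $C^3$ and supported in $[-2\kappa,M+4]$, that equals $h$ on $[-M-3,M+3]$ and has slope $O(1/\kappa)$ on $[-2\kappa,-\kappa]$. Extend it to $\tilde\varphi$, supported in a set of area $O(\kappa)$, with $\bar\partial\tilde\varphi=O(|\operatorname{Im}\lambda|^2)$ and $\tilde\varphi=h$ on $|\lambda|\le M+2$.

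Integrate \eqref{nu} against $-\pi^{-1}\bar\partial\tilde\varphi$, as in the Helffer-Sj\"ostrand formula. The right side becomes $\int\varphi'\,d\nu$, to which $[-2\kappa,-\kappa]$ contributes $O(1)$. On the left, replacing $N$ by $\hat N$ costs $O(\epsilon^{n-6})$. Stokes' theorem then gives
\begin{equation}\label{HS}
\int_{[-\kappa,M]}\varphi'\,d\nu=\frac1{2\pi i}\oint_{|\lambda|=M+1}h\,\hat N\hat N^\#\,\frac{d\lambda}\lambda+O(1).
\end{equation}

\emph{The uniform bound.} First take $h=1/(\lambda+M+6)$, with $\varphi'\le0$ on $[-\kappa,M]$ and $\varphi'\le-c<0$ on $[-M-4,M]$. The contour term in \eqref{HS} equals $|\hat N(-M-6)|^2/(M+6)\ge0$. Therefore $\nu([-M-4,M])\le C$. Next take $h=\lambda^m$, with $\varphi$ constant on $[-\kappa,-M-4]$. The contour term is now $mD_m$, and the left side is bounded. So $|D_m|\le C$.

\emph{The $L^2$ bounds.} Combining $|D_m|\le C$ with \eqref{Dm} gives $D_m^2\le C\sum_{j=1}^m|N_j|^2$. The norms $\|N_j\|=\|L_0^{j-1}u_{0+}\|$ are bounded. Finally, $L_0^{j-1}u_{0+}\to T_{u_0}^{j-1}u_{0+}$ in $L^2$, and this limit can be approximated by some $f\in\X$. For such $f$, \eqref{U} gives $xUf=U(G+\psi(L_0))f-Jf$. Thus $\|Uf\|_{L^2(|x|>\varrho)}=O(\varrho^{-1/2})$, which proves the last claim.
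\end{proof}

We can now state the main result. Write
\[
\overline D_m:=\frac1m\sum_{l=0}^{2P}(-1)^lv_l^m .
\]

\begin{theorem}\label{main}
Let $u_0\in\mathscr{P}$ and $K,m\ge1$. Let $D_m$ be the $m$th density of the solution of \eqref{hier} with initial condition $u_0$, and let $\D_m$ and $\theta^\epsilon$ be given by \eqref{profile} and \eqref{phases}.
\begin{enumerate}
\item[(a)] There are smooth functions $\D_{m,k}(x,\bt,\theta)$, defined off $\mathcal{C}$, such that for every $n\ge1$
\[
D_m(x,\bt)=\D_m(x,\bt,\theta^\epsilon)+\sum_{k=1}^{n-1}\epsilon^k\D_{m,k}(x,\bt,\theta^\epsilon)+O(\epsilon^n),
\]
uniformly on compact subsets of $\R^{K+1}\setminus\mathcal{C}$. The remainder obeys the same bound after any number of derivatives $\epsilon\partial_x$ and $\epsilon\partial_{t_k}$.
\item[(b)] For $2\le p<\infty$, $\|D_m-\D_m(\cdot,\bt,\theta^\epsilon)\|_{L^p(\R_x)}\to0$ as $\epsilon\downarrow0$.
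\item[(c)] $D_m\to\overline D_m$ weakly in $L^2(\R_x)$, and strongly in $L^2$ of the set where $P=0$.
\end{enumerate}
The limits in (b) and (c) are uniform for $\bt$ in compact sets. For $D_1=u$, the convergence in (c) is not strong on any set of positive measure where $P\ge1$.
\end{theorem}
\begin{proof}
Inserting Proposition~\ref{expand} into \eqref{Dm} gives the expansion in (a), and Proposition~\ref{closed} identifies its leading term. By Proposition~\ref{flow} and \eqref{hier}, every derivative of $D_m$ is bounded by a power of $1/\epsilon$. The same is true locally of each term of the expansion. Interpolating these bounds with a remainder of much higher order proves the claim about derivatives.

For (b), fix a point off $\mathcal{C}$. Then $\D_m(x,\bt,\theta^\epsilon)$ is an almost periodic function of $1/\epsilon$, so its supremum modulus equals its upper limit as $\epsilon\downarrow0$. By (a) and Proposition~\ref{bounds}, it is bounded independently of $(x,\bt,\epsilon)$. For large $|x|$ we have $P=0$ and $m\D_m=u_0(y_0)^m$, where $y_0=x+O(1)$ and $\partial_xy_0\to1$. So both $D_m$ and $\D_m$ are bounded and have uniformly small $L^2$ tails.

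Given $\bt_0$, the slice of $\mathcal{C}$ at $\bt_0$ lies in an open set of arbitrarily small measure. Since $\mathcal{C}$ is closed and its slices are locally uniformly bounded, this open set also contains the slices at all nearby $\bt$. Part (a) applies on the remaining compact set of $x$. This proves (b).

For (c), Proposition~\ref{algebra} shows that $\log\tau$ is holomorphic near the closed polydisc. Hence
\[
W_j-1=\operatorname{Re}\sum_{\mathbf{n}\in\mathbb{N}^P\setminus\{0\}}c_{j,\mathbf{n}}(x,\bt)\,e^{i\mathbf{n}\cdot\theta},
\]
with smooth coefficients that decay exponentially in $\mathbf{n}$. The entries of $\mathbf{n}$ are nonnegative and those of $\partial_x\Theta$ are positive, so $\mathbf{n}\cdot\partial_x\Theta>0$. No resonance can therefore occur. Integration by parts in $x$ shows that $W_j(\theta^\epsilon)\to1$ weakly off the caustic. With (b) and the bounds above, this gives the weak limit. Where $P=0$ we have $\D_m=\overline D_m$, which gives the strong limit.

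Finally, $u^2-2D_2=-\epsilon\mathcal{H}[u_x]$ is bounded in $L^2$ and tends weakly to zero. So $u^2$ tends weakly to $\sum_l(-1)^lv_l^2$. Expanding $\log(Q/\lambda)$ at infinity shows that this equals $\bar v^2+2\sum_jr_{2j-1}^2$. It exceeds the square of the weak limit $\bar v$ wherever $P\ge1$.
\end{proof}

We return to the reflectionless solutions $\tilde u$ that Miller and Xu attach to their admissible data. We use the following facts from \cite{MX12}.
\begin{itemize}
\item The function $\tilde u$ is a multisoliton, bounded in $L^2$, with $O(1/\epsilon)$ eigenvalues. With our sign for $L$, these lie in $(0,M]$. Let $\Lambda$ be the diagonal matrix that they form.
\item Up to a constant factor, the tau function is $\tilde\tau=\det(x-\mathbf{A})$. Here $\mathbf{A}=\mathbf{A}_0+\psi(\Lambda)+\frac{i\epsilon}2\Lambda^{-1}$, and $\mathbf{A}_0$ is Hermitian and independent of $(x,\bt)$.
\item For $2\le m\le K+1$, we have $m\tilde D_m=-2\epsilon\,\partial_{t_{m-1}}\operatorname{Im}\log\tilde\tau$, and $\tilde D_m\to\overline D_m$ as distributions in $(x,\bt)$.
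\item Before breaking, $\tilde u\to v_0$ strongly in $L^2(\R_x)$.
\end{itemize}

\begin{theorem}\label{ensemble}
For these solutions and $2\le m\le K+1$, $\tilde D_m\to\overline D_m$ weakly in $L^2(\R_x)$, uniformly for $\bt$ in compact sets. Before breaking, the convergence is strong.
\end{theorem}
\begin{proof}
For a multisoliton, $\tilde u_+$ lies in the span of the eigenfunctions of $L$, and the rest of the spectrum is $(-\infty,0]$; see \cite{Sun}. So $N$ is itself holomorphic in $|\lambda|>M$. The proof of Proposition~\ref{bounds}, with $\hat N=N$, then bounds $\tilde D_m$ in $L^\infty\cap L^2$.

Differentiating the tau function gives
\[
\tilde D_m=2\epsilon\operatorname{Re}\int_0^\infty e^{-i\xi x}\operatorname{tr}\big(e^{i\xi\mathbf{A}}\Lambda^{m-1}\big)\,d\xi .
\]
The matrices $e^{i\xi\mathbf{A}}$ are contractions of size $O(1/\epsilon)$. By Duhamel's formula, the $\bt$-derivatives of $\epsilon\operatorname{tr}(e^{i\xi\mathbf{A}}\Lambda^{m-1})$ are $O(\xi)$. Hence $\tilde D_m$ is equicontinuous in $\bt$ for the weak topology of $L^2$. Any limit point equals $\overline D_m$ as a distribution. It does so at every $\bt$, because $\overline D_m$ is weakly continuous in $\bt$ by Theorem~\ref{main}.

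If $\tilde u\to v_0$ in $L^2$, then $L\to T_{v_0}$ strongly on $H^1_+$, and hence in the strong resolvent sense. We have $N_j=\varphi_j(L)\tilde u_+$ for a fixed $\varphi_j\in C_c(\R)$, so each $N_j$ converges in $L^2$. By \eqref{Dm}, $\tilde D_m$ converges in $L^1+L^2$. Being uniformly bounded, it converges in $L^2$.
\end{proof}

Formula \eqref{profile} explains why all of the weak limits have the same form. Each interval $[v_{2j-1},v_{2j}]$ carries one nonnegative oscillating weight $W_j$ of mean one, and that weight is the same for every density. The heuristic argument in \cite{MX12} required rationally independent wavenumbers, and the need for multiphase averaging limited the $L^2$ result of \cite{BGGM} to one phase. Neither restriction is needed, because $\log\tau$ is holomorphic in the polydisc.

Our proof uses the smoothness of $u_0$, so it does not recover the weak limits of $u$ at finite regularity in \cite{G24,GH}. On the caustic itself we obtain uniform bounds but no pointwise asymptotics. Describing the transition layers there would require merging poles in $\E$ and degenerate critical points in the integrals $w_j$.

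\end{document}
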